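\documentclass{amsart}
\usepackage{amsmath,amssymb}
\theoremstyle{plain}\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}
\newcommand{\fa}{\mathfrak a}\newcommand{\fg}{\mathfrak g}
\newcommand{\fm}{\mathfrak m}\newcommand{\fn}{\mathfrak n}
\newcommand{\fl}{\mathfrak l}\newcommand{\fj}{\mathfrak j}
\newcommand{\fr}{\mathfrak r}\newcommand{\fu}{\mathfrak u}
\newcommand{\cW}{\mathcal W}\newcommand{\cE}{\mathcal E}
\newcommand{\cT}{\mathcal T}\newcommand{\bs}{\backslash}
\newcommand{\la}{\langle}\newcommand{\ra}{\rangle}
\newcommand{\RE}{\operatorname{Re}}\newcommand{\IM}{\operatorname{Im}}
\newcommand{\Ad}{\operatorname{Ad}}

\begin{document}
\title[Growth on the crown]{The growth of automorphic functions on the complex crown}
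\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Eigenfunctions on a compact quotient of a Riemannian symmetric space of noncompact type extend holomorphically to the complex crown. We determine their growth there, in arbitrary rank, for every sequence of joint eigenfunctions or narrow spectral clusters with a regular limiting direction, provided the restricted root system is reduced and has no factor $G_2$. It follows that the complex zeros have a universal limit distribution, that the order of vanishing is small compared with the frequency, and that there is no exponential decay on any set of positive measure.
\end{abstract}
\maketitle

\section{Introduction}
\noindent
A normalized Laplace eigenfunction $\phi$ of frequency $\tau$ on a compact real analytic manifold behaves much like a polynomial of degree $\tau$. It extends holomorphically to a fixed complex neighborhood, its order of vanishing is $O(\tau)$, and its norm on a fixed open set is at least $e^{-C\tau}$ \cite{DF}. The last bound persists for sums of eigenfunctions \cite{JL}. On the sphere these estimates are sharp. For quantum ergodic sequences much more is true: Zelditch \cite{Z1} proved that $\tau^{-1}\log|\phi|$ converges to the radius function of the Grauert tube, and deduced the limit distribution of the complex zeros.

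On a compact locally symmetric space of noncompact type one expects a result of this kind for \emph{every} sequence. The known approach is through quantum limits. These have full support on hyperbolic surfaces \cite{DJ}. On certain quotients of $\mathrm{SL}(n,\R)$ they have a Haar component \cite{AS}, a fact applied to complex zeros in \cite{Z2}. On real and complex hyperbolic manifolds their support contains the cosphere bundle of a totally geodesic submanifold \cite{KM,ADM}. The obstacle met in these works is the presence of closed orbits of intermediate subgroups. Moreover, quantum limits give no information on spectral clusters of width $o(\tau)$, since such a cluster can have almost all of its mass near one point.

For $X=G/K$ the natural place to study the question is the complex crown $\Xi=G\exp(i\Omega)\cdot x_o$ of \cite{AG}, to which all joint eigenfunctions extend \cite{KS1,KS2}. Kr\"otz, \'Olafsson and Stanton \cite{KOS} described the image of the heat kernel transform by means of the integrals of $|F|^2$ over the $G$-orbits in $\Xi$, which are given by Faraut's Gutzmer identity \cite{Fa}. The same identity gives the mean square of an automorphic function over each orbit. It does not say how the function is distributed along the orbit.

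In this article we show that, on the exponential scale, the distribution is uniform. Let $\Gamma\subset G$ be a cocompact lattice and $\xi\in\fa^*$ a regular unit vector. Let $\phi_j\in L^2(\Gamma\bs X)$ be unit vectors whose joint spectrum lies within $o(\tau_j)$ of $\tau_j\xi$, where $\tau_j\to\infty$. Theorem \ref{main} states that
$$\frac1{\tau_j}\log|\phi_j|\longrightarrow p_\xi\quad\hbox{in }L^1_{\rm loc}(\Xi),\qquad
p_\xi(g\exp(iY)\cdot x_o)=\max_{w\in\cW}\xi(wY),$$
with $\cW$ the Weyl group. This holds for every $\Gamma$ if the restricted root system is reduced and has no factor $G_2$. Examples are the groups $\mathrm{SL}(n,\R)$, $\mathrm{SL}(n,\C)$, $\mathrm{Sp}(n,\R)$ and $\mathrm{SO}(p,q)$, whatever closed orbits the quotient may contain. For the other root systems we need a density hypothesis on $\Gamma$. Singular directions $\xi$ are not treated, and we obtain no rate of convergence.

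The theorem determines the limit distribution of the complex zeros. It also improves the two classical bounds above to $o(\tau)$ and $e^{-o(\tau)}$, the second on any set of positive measure. The width $o(\tau)$ is optimal. For clusters these statements appear to be new even on hyperbolic surfaces, and they yield a subexponential observability estimate for waves.

We follow \cite{Z1} in passing to a plurisubharmonic limit. The points where this limit is extremal form a closed subset $S\subset\Gamma\bs G$, invariant under a maximal split torus. The main new step is Theorem \ref{invol}: a normal to $S$ along an unstable leaf forces a whole horocycle in the dual direction to lie in $S$. Its model is the microlocal form of Holmgren's theorem due to H\"ormander and Kashiwara (\cite{H1}, \S8.5, \cite{Sj}). As in \cite{ADM,KM}, we work with the fastest expanding directions and use Ratner's theorems. Theorem \ref{invol} allows us to go on and enlarge a proper homogeneous subset of $S$. No fractal uncertainty principle is used.

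\section{Symmetric spaces and their compact quotients}
\noindent
This section fixes the notation and collects the facts we need about the crown.

\subsection{The complex crown}
Let $G$ be a connected semisimple Lie group without compact factors, contained in a simply connected complexification $G_\C$. Let $K$ be a maximal compact subgroup, $X=G/K\subset X_\C=G_\C/K_\C$, and $x_o$ the base point. Write $\theta$ for the Cartan involution and $\kappa$ for the Killing form, and put $\la V,W\ra=-\kappa(V,\theta W)$ on $\fg$. Fix a maximal abelian subspace $\fa$ of the $(-1)$-eigenspace of $\theta$, with restricted roots $\Sigma$, root spaces $\fg^\alpha$, coroots $\alpha^\vee\in\fa$ and Weyl group $\cW$. Set $A=\exp\fa$ and $M=Z_K(\fa)$. The crown is the domain
$$\Xi=G\exp(i\Omega)\cdot x_o,\qquad \Omega=\{Y\in\fa: |\alpha(Y)|<\pi/2\hbox{ for all }\alpha\in\Sigma\}.$$

A positive system determines $N$, $\bar N=\theta N$, $P=MAN$ and $\rho$. It also determines a holomorphic map $\ell:\Xi\to\fa_\C$ with $\ell(x_o)=0$ and $z\in N_\C\exp(\ell(z))\cdot x_o$. One has $\ell(manz)=\log a+\ell(z)$, and the complex convexity theorem \cite{GK,KO} reads
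$$\IM\ell(G\exp(iY)\cdot x_o)={\rm conv}(\cW Y)\qquad(Y\in\Omega).$$

Fix a regular unit vector $\xi\in\fa^*$, and let $H_\xi\in\fa$ be its dual. We do not assume that $\xi$ is dominant, since the positive system will vary. By the convexity theorem,
\begin{equation}\label{pxi}
p_\xi(z):=\max_{k\in K}\xi(\IM\ell(kz))=\max_{w\in\cW}\xi(wY)\qquad(z\in G\exp(iY)\cdot x_o).
\end{equation}
This function is continuous, nonnegative and plurisubharmonic. For a small $p_0>0$, fixed from now on, put $Y_0=p_0H_\xi$ and $z_0=\exp(iY_0)\cdot x_o$.

\begin{lemma}\label{peak}
The following hold for every positive system.
\begin{enumerate}
\item For $V\in\fg$ and $n\in N$, the derivative of $\ell(\exp(tV)nz_0)$ at $t=0$ is the orthogonal projection of $\Ad(n^{-1})V$ to $\fa$.
\item The function $Pg\mapsto\xi(\IM\ell(gz_0))$ on $P\bs G$ attains its maximum $p_0$ only at $P$, and this maximum is nondegenerate.
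\end{enumerate}
\end{lemma}
\begin{proof}
For (1) we may take $n=e$. The claim is clear for $V\in\fm+\fa+\fn$. If $V\in\fg^{-\alpha}$ with $\alpha>0$, then $e^{-i\alpha(Y_0)}V+e^{i\alpha(Y_0)}\theta V$ lies in the isotropy algebra of $z_0$. So $V$ acts at $z_0$ like an element of $\fn_\C$, and the derivative is zero.

By (1), $P$ is a critical point of the function in (2). As $p_0\to0$, this function divided by $p_0$ converges in $C^2(M\bs K)$ to
$$\la\Ad(k)H_\xi,H_\xi\ra=1-\tfrac12|\Ad(k^{-1})H_\xi-H_\xi|^2 .$$
Since $H_\xi$ is regular, the limit has a unique and nondegenerate maximum at $M$.
\end{proof}

\subsection{Spectral clusters}
Let $\Gamma\subset G$ be a cocompact lattice. A joint eigenfunction of the invariant differential operators has parameter $\lambda\in\fa_\C^*$ if it has the same eigenvalues as $e^{(\rho+\lambda)\circ\ell}$. Let $\cE(\tau,\delta)\subset L^2(\Gamma\bs X)$ be the span of the joint eigenfunctions having a parameter with $|\lambda+i\tau\xi|\le\delta\tau$. Self-adjointness gives $-\bar\lambda\in\cW\lambda$. For small $\delta$ the imaginary part of $\lambda$ is regular, and so $\lambda=-i\nu$ with $\nu\in\fa^*$. Accordingly we write a unit vector of $\cE(\tau,\delta)$ as an orthogonal sum $\phi=\sum_\nu\phi_\nu$.

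Choose any positive system. Let $I_\nu$ be the space of functions on $G$ with $v(mang)=a^{\rho-i\nu}v(g)$, normed by $L^2(K)$, on which $G$ acts by right translation. This representation is unitary and irreducible \cite{Ko}. It contains the smooth vectors
$$e_{\nu,z}(g)=e^{(\rho-i\nu)(\ell(gz))}\qquad(z\in\Xi).$$
The diagonal matrix coefficients of $\phi_\nu$ and $e_{\nu,x_o}$ are multiples of the same spherical function. Hence there are intertwining maps $\iota_\nu:I_\nu\to L^2(\Gamma\bs G)$ with orthogonal ranges, such that $\iota_\nu(e_{\nu,x_o})=\phi_\nu$ and $\|\iota_\nu v\|=\|\phi_\nu\|\,\|v\|$. Sobolev's inequality on $\Gamma\bs G$ gives, for some $q$ and all $\tau\ge1$,
\begin{equation}\label{sob}
\Big|\sum_\nu\iota_\nu(v_\nu)(g)\Big|\le C\tau^q\max_\nu\|v_\nu\|_q\qquad(g\in G),
\end{equation}
where $\|\cdot\|_q$ is the $C^q$-norm on $K$.

A vector $v$ supported in $P\bar N$ will be identified with the function $y\mapsto v(\exp y)$ on $\bar\fn$. In this picture the norm is that of $L^2(\bar\fn)$, and $\fg$ acts by differential operators whose coefficients are polynomial in $y$ and $\nu$. Thus \eqref{sob} also holds with a Schwartz seminorm on $\bar\fn$, and $v\mapsto\iota_\nu(v)(g)$ defines a tempered distribution.

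The holomorphic extension of $\phi$ to $\Xi$ is given by
\begin{equation}\label{ext}
\phi(gz)=\sum_\nu\iota_\nu(e_{\nu,z})(g),
\end{equation}
and Gutzmer's identity takes the form
\begin{equation}\label{gutz}
\int_{\Gamma\bs G}|\phi(gz)|^2\,dg=\sum_\nu\|\phi_\nu\|^2\int_K|e_{\nu,z}(k)|^2\,dk .
\end{equation}

\subsection{Plurisubharmonic limits}\label{psh}
Let $v_j$ be plurisubharmonic functions on a connected manifold which are locally uniformly bounded above and do not tend to $-\infty$ locally uniformly. Then a subsequence converges in $L^1_{\rm loc}$ to a plurisubharmonic function $v$, and along this subsequence
\begin{equation}\label{hartogs}
v(z)=\limsup_{j\to\infty,\ z'\to z}v_j(z')
\end{equation}
(\cite{H2}, Th.\ 3.2.12 and 3.2.13). Moreover $\limsup_jv_j=v$ outside a pluripolar set (\cite{BT}, Th.\ 7.1). A pluripolar subset of $G_\C$ meets $G$ in a null set \cite{Sa}.

\section{Growth on the crown}
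\noindent
For the rest of the paper $\tau_j\to\infty$, $\delta_j\to0$, and $\phi_j\in\cE(\tau_j,\delta_j)$ are unit vectors. The index $j$ is often suppressed.

\subsection{The extremal set and its basic properties}
The functions $u_j=\tau_j^{-1}\log|\phi_j|$ are plurisubharmonic on $\Xi$ and $\Gamma$-invariant. By \eqref{pxi}, \eqref{sob} and \eqref{ext}, we have $u_j\le p_\xi+o(1)$ locally uniformly. The right side of \eqref{gutz} at $z=z_0$ is $e^{2\tau(p_0+o(1))}$. So there are $g_j$ in a compact subset of $G$ with $u_j(g_jz_0)\to p_0$. Every subsequence therefore has a further subsequence along which $u_j$ converges to a plurisubharmonic function $u\le p_\xi$. Given such a subsequence, we define the \emph{extremal set}
$$S=\{g\in\Gamma\bs G: u(gz_0)=p_0\}.$$

\begin{lemma}\label{basic}
The set $S$ is nonempty, closed and $A$-invariant. If $S=\Gamma\bs G$, then $u=p_\xi$.
\end{lemma}
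\begin{proof}
By \eqref{hartogs}, $S$ contains every limit point of the $g_j$. It is closed because $u$ is upper semicontinuous. Let $\Omega^+$ be the intersection of $\Omega$ with the open chamber containing $H_\xi$. On $\fa+i\Omega^+$ the function $u(g\exp(Z)\cdot x_o)-\xi(\IM Z)$ is plurisubharmonic and nonpositive. If $g\in S$, it vanishes at $iY_0$, and hence everywhere. This proves the invariance. It also proves the last claim, since $G\exp(i\Omega^+)\cdot x_o$ has full measure in $\Xi$.
\end{proof}

\subsection{The limit}
Call $\alpha\in\Sigma$ \emph{tame} if $|\gamma(\alpha^\vee)|\le2$ for all $\gamma\in\Sigma$. The only roots that are not tame are the short roots of $G_2$ and the roots $\alpha$ with $2\alpha\in\Sigma$. Let $G^\circ$ be the subgroup generated by the $\exp\fg^\alpha$ with $\alpha$ tame. If $\Sigma$ is reduced and has no factor $G_2$, then $G^\circ=G$, and the hypothesis of the following theorem holds for every $\Gamma$.

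\begin{theorem}\label{main}
Assume that every orbit of $G^\circ$ in $\Gamma\bs G$ is dense. Then
$$\tau_j^{-1}\log|\phi_j|\longrightarrow p_\xi\quad\hbox{in }L^1_{\rm loc}(\Xi).$$
\end{theorem}

The proof occupies Sections \ref{sinv} and \ref{sdyn}. We first draw the consequences.

\begin{corollary}\label{cor}
Under the same assumption the following hold.
\begin{enumerate}
\item The zero currents satisfy $\tau_j^{-1}[\phi_j=0]\to\frac i\pi\partial\bar\partial p_\xi$ on $\Xi$.
\item For every $z\in\Xi$ and every set $U\subset\Gamma\bs G$ of positive measure,
$$\int_U|\phi_j(gz)|^2\,dg=e^{2\tau_j(p_\xi(z)+o(1))}.$$
In particular, $\phi_j$ has $L^2$-norm $e^{-o(\tau_j)}$ on every subset of $\Gamma\bs X$ of positive measure.
\item The maximal order of vanishing of $\phi_j$ on $\Gamma\bs X$ is $o(\tau_j)$.
\end{enumerate}
\end{corollary}
\begin{proof}
Part (1) follows from the Poincar\'e--Lelong formula.

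In (2) the upper bound is clear. If the lower bound fails, there are $c>0$ and a subsequence along which
$$\sum_je^{2\tau_j(c-p_\xi(z))}\int_U|\phi_j(gz)|^2\,dg<\infty .$$
Then $\limsup u_j(gz)\le p_\xi(z)-c$ for almost all $g\in U$. But $g\mapsto gz$ is a holomorphic submersion on $G_\C$. So by \S\ref{psh} we have $\limsup u_j(gz)=p_\xi(z)$ for almost all $g\in G$, a contradiction.

If (3) fails, then along a subsequence $\phi_j$ vanishes to order at least $c\tau_j$ at points converging to some $x\in X$. The Schwarz lemma gives $p_\xi(z)\le C+c\log|z-x|$ in coordinates near $x$. This is impossible since $p_\xi\ge0$.
\end{proof}

\begin{remark}
The condition $\delta_j\to0$ cannot be relaxed. For fixed $\delta$, Weyl's law gives $\dim\cE(\tau,\delta)\ge c\,\tau^{\dim X}$ for large $\tau$. So some nonzero element vanishes to order at least $c'\tau$ at a given point.
\end{remark}

In rank one the regularity of $\xi$ is automatic. Part (2) of the next statement says that, on a hyperbolic manifold, the constant in the exponential cost of unique continuation for waves \cite{Le,LL} tends to zero as the time of observation grows.

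\begin{corollary}
Let $U$ be a nonempty open subset of a compact real hyperbolic manifold, and let $0<\varepsilon<1$. There are $\delta,T>0$ such that the following hold for large $\tau$.
\begin{enumerate}
\item If $\phi$ has $\sqrt{-\Delta}$-spectrum in $[(1-\delta)\tau,(1+\delta)\tau]$, then $\|\phi\|\le e^{\varepsilon\tau}\|\phi\|_{L^2(U)}$.
\item If $f$ has $\sqrt{-\Delta}$-spectrum in $[0,\tau]$, then
$\|f\|\le e^{\varepsilon\tau}\|e^{it\sqrt{-\Delta}}f\|_{L^2((-T,T)\times U)}$.
\end{enumerate}
\end{corollary}
\begin{proof}
Pass to an orientable cover. A failure of (1) for all $\delta$ would produce a sequence contradicting Corollary \ref{cor}(2).

For (2), let $\|f\|=1$. Choose $\lambda_0\in[0,\tau]$ such that the part of $f$ with spectrum in $[\lambda_0,\lambda_0+1]$ has norm at least $(\tau+1)^{-1/2}$. With $\beta>0$ small, $T=2e/\beta$ and $k=\lceil\tau\rceil$, put
$$m(\lambda)=\Big(\frac{\sin(T(\lambda-\lambda_0)/k)}{T(\lambda-\lambda_0)/k}\Big)^k .$$
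This is the Fourier transform of a function of size $O(\tau)$ supported in $[-T,T]$. Hence $\|m(\sqrt{-\Delta})f\|_{L^2(U)}$ is at most $C\tau$ times the space-time norm in (2).

For large $\tau$ we have $m\ge\frac12$ on $[\lambda_0,\lambda_0+1]$, and $|m|\le e^{-\tau}$ where $|\lambda-\lambda_0|\ge\beta\tau$. So $m(\sqrt{-\Delta})f=\phi+O(e^{-\tau})$, where $\phi$ has spectrum within $\beta\tau$ of $\lambda_0$ and $\|\phi\|\ge\frac12(\tau+1)^{-1/2}$. It remains to show that $\|\phi\|\le Ce^{\varepsilon\tau/2}\|\phi\|_{L^2(U)}$ for small $\beta$. If $\lambda_0\ge\sqrt\beta\,\tau$, this follows from (1). Otherwise it follows from the bound $\|\phi\|\le Ce^{C\Lambda}\|\phi\|_{L^2(U)}$ of \cite{JL}, valid for spectrum in $[0,\Lambda]$, with $\Lambda=2\sqrt\beta\,\tau$.
\end{proof}

\section{The extremal set is involutive}\label{sinv}
\noindent
For $H\in\fa$ and $g\in\Gamma\bs G$, let $\Lambda_H(g)$ be the set of limit points of $g\exp(-tH)$ as $t\to+\infty$. A unit vector $\omega$ is an \emph{exterior normal} of a closed subset $F$ of a Euclidean space if there are $x\in F$ and $R>0$ such that the open ball $B(x+R\omega,R)$ misses $F$.

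Let $\alpha$ be a tame root and $H=\alpha^\vee$. Denote by $\fu^\pm$ the eigenspaces of $\operatorname{ad}H$ for the eigenvalues $\pm2$. These are abelian subalgebras, and $\fg^\alpha\subset\fu^+$. Put
$$F_g=\{x\in\fu^-:g\exp(-x)\in S\},\qquad \eta_E=-\theta[H_\xi,E]\quad(E\in\fu^+).$$
Since $\xi$ is regular, $E\mapsto\eta_E$ is an isomorphism from $\fu^+$ onto $\fu^-$.

\begin{theorem}\label{invol}
Let $\omega$ be an exterior normal of $F_g$, and let $g'\in\Lambda_H(g)$. Then $g'\exp E\in S$ for all $E\in\fu^+$ with $\eta_E\in\R\omega$.
\end{theorem}

Throughout this section the positive system is chosen so that $H$ is dominant. A sequence is called \emph{small} if it is $O(e^{-c\tau_j})$ for some $c>0$.

\subsection{Changing the phase in flat space}
A \emph{phase of frequency} $\eta\in\R^m$ is a holomorphic germ $\Psi$ at $0\in\C^m$ with $\Psi(0)=0$, $\Psi'(0)=i\eta$ and $\RE\Psi''(0)$ negative definite. We write $\chi$ for a cutoff function on $\R^m$ which equals $1$ near $0$ and has sufficiently small support. A change of $\chi$ alters the expressions below by small amounts only.

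The following lemma is a version, for varying phases, of Sj\"ostrand's theorem \cite{Sj} that the analytic wave front set does not depend on the transform used to define it. We give a direct proof.

\begin{lemma}\label{phase}
Let $T_j$ be distributions near $0\in\R^m$ with $|T_j(f)|\le e^{o(\tau_j)}\|f\|_{C^q}$. Let $\Psi_j(w,y)\to\Psi(w,y)$ and $\Phi_j(y)\to\Phi(y)$ be holomorphic functions converging uniformly near $w=y=0$ in $\C^m$. Assume that $\Psi(0,\cdot)$ and $\Phi$ are phases of the same frequency, and that $\det\partial_w\partial_y\Psi(0,0)\ne0$. If $T_j(\chi e^{\tau\Psi_j(w,\cdot)})$ is small, uniformly for $w$ near $0$, then $T_j(\chi e^{\tau\Phi_j})$ is small.
\end{lemma}
\begin{proof}
Multiplying $T_j$ by a character, we may assume that the frequency is $0$. We may also subtract $\Psi_j(w,0)$ from $\Psi_j$, after shrinking the range of $w$. Fix a small polydisc $\Delta$ about $0$, and take $\chi$ supported in $\Delta$. For real $y\in\Delta$ and small $w$,
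$$\RE\Psi(w,y)\le-c|y|^2+C|w||y|\le C_0|w|^2 .$$
For $b\in H^\infty(\Delta)$ put $L_j(w)b=T_j(\chi be^{\tau\Psi_j(w,\cdot)})$. Then $L_j$ is holomorphic with values in $H^\infty(\Delta)^*$, and $\|L_j(w)\|\le e^{\tau(C_0|w|^2+o(1))}$.

We first show that $\|L_j(0)\|$ is small. Fix a small $r>0$, and let $w_j$ maximize $\|L_j(w)\|e^{-2C_0\tau|w|^2}$ on $|w|\le r$. If $|w_j|\ge r/2$, then $\|L_j(0)\|\le e^{-\tau(C_0r^2/4-o(1))}$. Suppose that $|w_j|<r/2$, and set $\beta=4C_0\bar w_j$. Maximality gives
$$\|L_j(w)e^{-\tau\beta\cdot(w-w_j)}\|\le\|L_j(w_j)\|\,e^{2C_0\tau|w-w_j|^2}.$$
Put $h_k=\partial_{w_k}\Psi_j(w_j,\cdot)-\beta_k$. Cauchy's estimate on discs of radius $\tau^{-1/2}$ yields
\begin{equation}\label{cauchy}
|L_j(w_j)(h_kb)|\le C\tau^{-1/2}\|L_j(w_j)\|\,\|b\|_\infty .
\end{equation}

The map $y\mapsto\partial_w\Psi_j(w_j,y)$ vanishes at $0$, and its derivative is close to a fixed invertible matrix. So, for small $r$ and large $j$, the $h_k$ have a common zero $y_*\in\frac12\Delta$. Moreover $h(y)=B(y)(y-y_*)$, where the holomorphic matrix $B^{-1}$ is bounded on $\Delta$ uniformly in $j$. Dividing by the coordinates of $y-y_*$ one at a time, we can write any $b\in H^\infty(\Delta)$ as
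$$b=b(y_*)+\sum_kh_kb_k,\qquad\|b_k\|_\infty\le C\|b\|_\infty .$$
Now \eqref{cauchy} gives $\|L_j(w_j)\|\le|L_j(w_j)1|+C\tau^{-1/2}\|L_j(w_j)\|$. Hence $\|L_j(0)\|\le\|L_j(w_j)\|\le2|L_j(w_j)1|$, which is small by assumption.

Finally, consider the subharmonic functions
$$v_j(t)=\tau^{-1}\log\big|T_j\big(\chi e^{\tau((1-t)\Psi_j(0,\cdot)+t\Phi_j)}\big)\big| .$$
Both limiting phases are $O(|y|^2)$ and have real part at most $-c|y|^2$ for real $y$. So $v_j\le o(1)$ on a connected neighborhood of $[0,1]$ in $\C$. Taking $b=e^{\tau t(\Phi_j-\Psi_j(0,\cdot))}$, we see that $v_j\le-c<0$ on a fixed disc about $0$. The two-constants theorem gives $\limsup v_j(1)<0$.
\end{proof}

\subsection{Wave packets on $\bar\fn$}
Write $\nu'=\nu-\tau\xi$, so that $|\nu'|=o(\tau)$. For $g\in G$ and $Z\in\fa_\C$ define a tempered distribution on $\bar\fn$ by
$$T_{g,Z}(f)=\sum_\nu e^{-i\nu'(Z)}\iota_\nu(f)(g).$$
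By \eqref{sob}, $|T_{g,Z}(f)|\le e^{o(\tau)}\|f\|_q$, uniformly in $g$ and locally uniformly in $Z$. Take coordinates on $\bar\fn$ with respect to an orthonormal basis of root vectors. For $s=(s_k)$ with $s_k>0$, and $x,\eta\in\bar\fn$, put
$$\psi^s_{x,\eta}(y)=\exp\Big(\tau\sum_k\big(i\eta_k(y_k-x_k)-s_k(y_k-x_k)^2\big)\Big).$$
Fix $Z_0\in\fa_\C$ and define the \emph{decay rate}
$$d^s(g,x,\eta)=\liminf\ -\tau_j^{-1}\log|T_{g',Z}(\psi^s_{x',\eta'})|\ \in[0,\infty],$$
the limit being taken as $j\to\infty$ and $(g',Z,x',\eta')\to(g,Z_0,x,\eta)$. It is lower semicontinuous on $\Gamma\bs G\times\bar\fn\times\bar\fn$. We omit $s$ when all $s_k=1$.

\begin{lemma}\label{rate}
\begin{enumerate}
\item $d^s$ does not depend on $Z_0$.
\item Let $a\in A$, and let $D$ be the diagonal matrix of $\Ad(a^{-1})$ on $\bar\fn$. Then $d^s(ga,x,\eta)=d^{D^2s}(g,D^{-1}x,D\eta)$.
\item For any $s$ and $s'$,
$$d^s(g,x,\eta)\ge\inf_{x',\eta'}\Big(d^{s'}(g,x',\eta')+\sum_k\frac{s_ks'_k}{s_k+s'_k}(x_k-x'_k)^2+\sum_k\frac{(\eta_k-\eta'_k)^2}{4(s_k+s'_k)}\Big).$$
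In particular, the zero set of $d^s$ does not depend on $s$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Suppose that the rate at $Z_0$ is $d_0<\infty$, and let $(g_j,Z_j,x_j,\eta_j)$ realize it along a subsequence. The functions $Z\mapsto\tau^{-1}\log|T_{g_j,Z}(\psi^s_{x_j,\eta_j})|$ have a plurisubharmonic limit point $v\le0$ on $\fa_\C$ with $v(Z_0)\ge-d_0$. Being bounded above, $v$ is constant. By \eqref{hartogs}, the rate at any other point of $\fa_\C$ is at most $d_0$.

(2) This follows from (1) and the identity $T_{ga,Z}(f)=a^{\rho-i\tau\xi}\,T_{g,Z+\log a}(f\circ D)$.

(3) Apply $T_{g,Z}$ to the inversion formula
$$\psi^s_{x,\eta}=c(\tau)\iint\la\psi^s_{x,\eta},\psi^{s'}_{x',\eta'}\ra_{L^2}\,\psi^{s'}_{x',\eta'}\,dx'\,d\eta',$$
where $c(\tau)$ is a constant times a power of $\tau$. Up to another such factor, the scalar product has modulus $e^{-\tau Q}$, where $Q$ is the quadratic expression in the statement. Large $(x',\eta')$ are negligible because of the tempered bound. On a compact set, bound the integrand by its maximum and pass to a subsequence along which the maximum points converge. This gives the inequality. The last claim follows from lower semicontinuity.
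\end{proof}

\subsection{From the crown to the boundary}

\begin{lemma}\label{link}
For $x\in\bar\fn$ and $E\in\fu^+$,
$$g\exp(-x)\in S\iff d(g,x,0)=0,\qquad g\exp E\in S\iff d(g,0,\eta_E)=0 .$$
\end{lemma}
\begin{proof}
Write $h=\exp(-x)n$, where $n=e$ and $\eta=0$ in the first case, and $x=0$, $n=\exp E$ and $\eta=\eta_E$ in the second. For $Z\in\fa_\C$ write $Z^2=\kappa(Z,Z)$. Define a distribution on $\bar\fn\times\fa$ by
$$\cT_g(f)=\Big(\frac\tau\pi\Big)^{\dim\fa/2}\sum_\nu e^{\nu'(Y_0)+|\nu'|^2/4\tau}\int_\fa e^{-i\nu'(Z)}\iota_\nu(f(\cdot,Z))(g)\,dZ .$$
It is bounded by $e^{o(\tau)}$ times a Schwartz seminorm, uniformly in $g$. Evaluating the Gaussian integral, we find
\begin{equation}\label{gauss}
\cT_g\big(f(y)e^{-\tau(Z+iY_0-\zeta(y))^2}\big)=\sum_\nu\iota_\nu\big(fe^{-i\nu'(\zeta)}\big)(g).
\end{equation}
Here either $f$ has compact support and $\zeta$ is a smooth $\fa_\C$-valued function, or $f$ is a Schwartz function and $\zeta$ is constant. We shall compare two families of phases at the point $(y,Z)=(x,0)$.

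The first family is
$$i\la\eta,y-x\ra-|y-x|^2+w_1\cdot(y-x)-(Z-w_2)^2,\qquad w=(w_1,w_2)\hbox{ near }0 .$$
At $w=0$ it is a phase of frequency $(\eta,0)$, and its mixed Hessian is invertible. By \eqref{gauss}, pairing $\cT_g$ with the corresponding exponentials gives the numbers $T_{g,w_2+iY_0}(\psi_{x',\eta'})$, up to factors $e^{O(|w|)\tau}$. Here $(x',\eta')$ ranges over a neighborhood of $(x,\eta)$.

The second family is parametrized by $z$ near $hz_0$. With $\zeta=\ell(\exp(y)z)$, put
$$\Psi(z;y,Z)=-i\xi(\zeta)-p_0-(Z+iY_0-\zeta)^2,\qquad\Psi_j=\Psi+\rho(\zeta)/\tau_j .$$
Let $z=hz_0$. Then $\zeta=iY_0$ at $y=x$. If $n=\exp E$, then $\Ad(n)H_\xi=H_\xi+[E,H_\xi]$, because $\fu^+$ is abelian. So Lemma \ref{peak}(1) shows that $\Psi$ has gradient $(i\eta,0)$ at $(x,0)$, and that $\IM\zeta-Y_0=O(|y-x|^2)$. For real $(y,Z)$,
$$\RE\Psi=\xi(\IM\zeta)-p_0+|\IM\zeta-Y_0|^2-|Z-\RE\zeta|^2 .$$
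By Lemma \ref{peak}(2), $\Psi(hz_0;\cdot)$ is therefore a phase of frequency $(\eta,0)$.

Its mixed Hessian is invertible as well. Indeed, suppose that a tangent vector $v$ at $hz_0$ lies in the kernel. The equation $\partial_v\partial_Z\Psi=0$ says that $\partial_v\zeta=0$. So the translate of $v$ by $\exp x$ is the value at $nz_0$ of the vector field of some $V\in\fn_\C$. Put $f=\xi\circ\ell$. The equation $\partial_v\partial_y\Psi=0$ now says that $V(Wf)(nz_0)=0$ for $W\in\bar\fn$. The same holds for $W\in\fm+\fa+\fn$, for then $Wf$ is constant. Since $Vf=0$, Lemma \ref{peak}(1) gives $\kappa(\Ad(n)H_\xi,[V,W])=0$ for all $W\in\fg$. Thus $V$ commutes with $\Ad(n)H_\xi$, and $V=0$ by regularity.

By Lemma \ref{peak}(2) and \eqref{sob}, cutting off the vectors in \eqref{ext} near $y=x$ changes $e^{-p_0\tau}\phi(gz)$ by a small amount. Applying \eqref{gauss} and then cutting off in $Z$, we obtain
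\begin{equation}\label{crownfbi}
e^{-p_0\tau}\phi(gz)=\cT_g\big(\chi e^{\tau\Psi_j(z;\cdot)}\big)+O(e^{-c\tau}),
\end{equation}
uniformly in $g\in G$ and in $z$ near $hz_0$.

Suppose that $gh\notin S$ and $d(g,x,\eta)=0$. Along a subsequence there are $(g_j,Z_j,x_j,\eta_j)\to(g,iY_0,x,\eta)$ with $|T_{g_j,Z_j}(\psi_{x_j,\eta_j})|=e^{-o(\tau)}$. By \eqref{hartogs} and \eqref{crownfbi}, the second family gives uniformly small values for $\cT_{g_j}$. This contradicts Lemma \ref{phase}.

Conversely, suppose that $gh\in S$ and $d(g,x,\eta)>0$. The first family gives uniformly small values for $\cT_g$. By \eqref{hartogs}, along a subsequence there are $z_j\to hz_0$ with $u_j(gz_j)\to p_0$. In view of \eqref{crownfbi}, this contradicts Lemma \ref{phase} with $\Phi_j=\Psi_j(z_j;\cdot)$.
\end{proof}

\subsection{Proof of Theorem \ref{invol}}
Replacing $g$ by $g\exp(-x)$ with $x\in\fu^-$ translates $F_g$ and does not change $\Lambda_H(g)$. So we may assume that $0\in F_g$ and that $B(R\omega,R)$ misses $F_g$. By Lemma \ref{link},
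\begin{equation}\label{touch}
d(g,0,0)=0,\qquad d(g,x,0)>0\quad(x\in\fu^-,\ |x-R\omega|<R).
\end{equation}
Suppose that the conclusion fails. Then $d(g',0,t_0\omega)>0$ for some real $t_0$. Choose $\lambda_n\to\infty$ with $ga_n\to g'$, where $a_n=\exp(-\lambda_nH)$. By lower semicontinuity there are $c,r>0$ such that, for large $n$,
\begin{equation}\label{hole}
d(ga_n,x,\eta)\ge c\qquad(|x|\le2r,\ |\eta-t_0\omega|\le2r).
\end{equation}
Put $\sigma=e^{-2\lambda_n}$. Let $s_k=\sigma$ for the coordinates in $\fu^-$, and $s_k=1$ for the others. We prove two lower bounds for $d^s$.

\smallskip
\emph{First bound.} For large $n$,
\begin{equation}\label{b1}
d^s(g,0,\sigma t\omega)\ge\sigma r^2/8\qquad(|t-t_0|\le r).
\end{equation}
The matrix $D$ of $\Ad(a_n^{-1})$ has the entry $\sigma$ on $\fu^-$. Since $\alpha$ is tame, its other entries are $\sigma^{1/2}$ or $1$. Hence the entries of $D^{-2}s$ lie between $1$ and $\sigma^{-1}$. By parts (2) and (3) of Lemma \ref{rate}, the left side of \eqref{b1} equals
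$$d^{D^{-2}s}(ga_n,0,t\omega)\ge\inf_{x,\eta}\Big(d(ga_n,x,\eta)+\frac12|x|^2+\frac\sigma8|\eta-t\omega|^2\Big).$$
Now \eqref{b1} follows from \eqref{hole}.

\smallskip
\emph{Second bound.} Put $R_1=|t_0|+r+1$. For every $\varepsilon>0$ and all large $n$,
\begin{equation}\label{b2}
d^s(g,b\omega,\sigma t\omega)\ge\sigma(b^2-\varepsilon)\qquad(0\le b\le R,\ |t|\le R_1).
\end{equation}
Suppose that this fails for infinitely many $n$. Then Lemma \ref{rate}(3) provides $\eta$ and $x=x'+x''$, with $x'\in\fu^-$ and $x''\perp\fu^-$, such that
$$d(g,x,\eta)+\frac{\sigma}{1+\sigma}|x'-b\omega|^2+\frac12|x''|^2+\frac18|\eta-\sigma t\omega|^2<\sigma(b^2-\varepsilon).$$
Let $n\to\infty$ along a subsequence. In the limit $x''=\eta=0$, $d(g,x',0)=0$ and $|x'-b\omega|<b$. Since $B(b\omega,b)\subset B(R\omega,R)$, this contradicts \eqref{touch}.

\smallskip
\emph{Conclusion.} Fix $\varepsilon>0$, to be specified below, and an $n$ for which both bounds hold. Let $(g_j,Z_j,x_j,\eta_j)$ be any sequence tending to $(g,Z_0,0,0)$. Consider the subharmonic functions
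$$U_j(\zeta)=\frac1{\sigma\tau_j}\log\big|T_{g_j,Z_j}\big(e^{i\sigma\tau_j\zeta\la\omega,\cdot\ra}\psi^s_{x_j,\eta_j}\big)\big|\qquad(\zeta=t-2ib\in\C).$$
The test function is $\psi^s_{x_j+b\omega,\,\eta_j+\sigma t\omega}$ times a constant of modulus $e^{\sigma\tau(b^2+o(1))}$. Thus, for $\zeta_j\to\zeta$,
$$\limsup U_j(\zeta_j)\le b^2-\sigma^{-1}d^s(g,b\omega,\sigma t\omega).$$
Let $\Pi$ be the rectangle $|t|<R_1$, $0<b<R$, and let $I=[t_0-r,t_0+r]\subset\partial\Pi$. Up to errors that are $o(1)$ locally uniformly, we have
$$U_j\le b^2\ \hbox{ on }\C,\qquad U_j\le\varepsilon\ \hbox{ on }\overline\Pi,\qquad U_j\le-r^2/8\ \hbox{ on }I .$$

The harmonic measure of $I$ in $\Pi$ is a positive harmonic function. By Hopf's lemma it is at least $c_1b$ near $\zeta=0$, with $c_1>0$ independent of $\varepsilon$ and $n$. So $U_j\le\varepsilon-c_1r^2b/8+o(1)$ in the part of $\Pi$ near $0$. Taking the mean over a small circle $|\zeta|=\varrho$, we get
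$$\limsup U_j(0)\le\varepsilon+\frac{\varrho^2}4-\frac{c_1r^2\varrho}{16\pi}.$$
The right side is negative if first $\varrho$ and then $\varepsilon$ are chosen small. As the sequence was arbitrary, $d^s(g,0,0)>0$. By Lemma \ref{rate}(3) this contradicts \eqref{touch}. \qed

\section{The extremal set contains an orbit of $G^\circ$}\label{sdyn}
\noindent
The rest of the argument is dynamical. It uses only that $S$ is nonempty, closed and $A$-invariant, and that Theorem \ref{invol} holds for every tame root.

\begin{theorem}\label{orbit}
There is $g\in\Gamma\bs G$ with $gG^\circ\subset S$.
\end{theorem}

We need two results of Ratner. First, let $U\subset G$ be a connected subgroup generated by unipotent one-parameter subgroups. Then the closure of $\Gamma gU$ is $\Gamma gJ$, for a closed connected subgroup $J\supset U$, and this orbit carries a $J$-invariant probability measure which is ergodic for $U$ \cite{R2,R3}. Second, as $g$ and the one-parameter unipotent subgroup $U$ vary, only countably many groups $gJg^{-1}$ occur (\cite{R1}, Th.\ 1.1, \cite{DM}, Th.\ 2.1).

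\subsection{A maximal subgroup}
Consider the subalgebras $\fl\subset\fg$ generated by a possibly empty set of root vectors, and their analytic subgroups $L$. These subalgebras are $\fa$-stable. Among those for which $S$ contains an $L$-orbit, choose one of maximal dimension. Put $\fl^\gamma=\fl\cap\fg^\gamma$. Fix $H_0\in\fa$ at which the elements of $\Sigma\cup\{0\}$ take distinct values.

\begin{lemma}\label{grow}
If $E$ is a root vector and $gL\exp(\R E)\subset S$, then $E\in\fl$.
\end{lemma}
\begin{proof}
Regard $S$ as a subset of $G$. For $l\in L$ the closure of $\Gamma gl\exp(\R E)$ has the form $\Gamma J_lgl$, where $J_l$ belongs to a countable family and $\Ad(gl)E\in\fj_l$. For each $J$ in the family, the analytic set $\{l\in L:\Ad(gl)E\in\fj\}$ is either null or all of $L$. So $\fj_l\supset\Ad(gL)E$ for almost every $l$.

Let $L'$ be the group generated by the $L$-conjugates of $\exp(\R E)$. Then $gL'l\subset J_lgl\subset S$ for almost every $l$, and hence $gL'L\subset S$. But $L'L$ is the group generated by $L$ and $\exp(\R E)$. By maximality, $E\in\fl$.
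\end{proof}

\begin{lemma}\label{nondeg}
The set $S$ carries a probability measure invariant under $A$ and $L$. Moreover, $\kappa$ pairs $\fl^\gamma$ and $\fl^{-\gamma}$ nondegenerately for each $\gamma\in\Sigma$.
\end{lemma}
\begin{proof}
Let $gL\subset S$, and let $gJ$ be its closure. The $L$-invariant probability measures on $S$ form a nonempty compact convex set on which the abelian group $A$ acts. A fixed point gives the first claim.

Let $V\in\fj$ be orthogonal to $\fl$, and suppose that $V\notin\fm+\fa$. For a suitable sign and $a_t=\exp(\pm tH_0)$, the lines $\R\Ad(a_t^{-1})V$ converge to $\R E$, where $E\perp\fl$ is a nonzero root vector. We have $ga_tL\exp(\R\Ad(a_t^{-1})V)\subset gJa_t\subset S$. Passing to a limit point of $ga_t$ contradicts Lemma \ref{grow}.

Thus $\fj\subset\fl+\fm+\fa$, and $A$ normalizes $J$. With respect to a fixed Haar measure on $J$, the orbit $gaJ$ has volume $\det(\Ad(a^{-1})|_\fj)\operatorname{vol}(gJ)$. These volumes are bounded below, since $\Gamma\bs G$ is compact. So the determinant is identically $1$, that is,
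$$\sum_\gamma(\dim\fl^\gamma)\,\gamma=0 .$$

Let $\fr$ be the kernel of $\kappa$ on $\fl$. It is an $\fa$-stable ideal of $\fl$. The spaces $\fl^\gamma/\fr^\gamma$ and $\fl^{-\gamma}/\fr^{-\gamma}$ are dual, so $\sum(\dim\fr^\gamma)\gamma=0$ as well. Suppose that $\Sigma'=\{\gamma:\fr^\gamma\ne0\}$ is nonempty. Take a relation $\gamma_1+\dots+\gamma_k=0$ with $\gamma_i\in\Sigma'$ and $k\ge2$ minimal. After renumbering, $\la\gamma_1,\gamma_2\ra<0$. For nonzero $E_i\in\fr^{\gamma_i}$ we then have $[E_1,E_2]\ne0$, by the representation theory of the $\mathfrak{sl}_2$-triple through $E_1$.

If $\gamma_1+\gamma_2\ne0$, this root lies in $\Sigma'$ and the relation can be shortened. If $\gamma_1+\gamma_2=0$, then $\kappa(E_1,E_2)=0$ forces $[E_1,E_2]\in\fm$. But $\kappa$ is definite on $\fm$ and vanishes on $\fr$. Both cases are impossible, so $\Sigma'$ is empty.
\end{proof}

\subsection{Proof of Theorem \ref{orbit}}
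Let $\mu$ be the measure of Lemma \ref{nondeg}. For $H\in\fa$, let $L_H$ be the group generated by the $\exp\fl^\gamma$ with $\gamma(H)\ne0$. By Mautner's lemma, almost every ergodic component of $\mu$ for the flow $\exp(\R H)$ is $L_H$-invariant. By Birkhoff's theorem, for almost every $g$ the set $\Lambda_H(g)$ contains the support of the component of $g$, and this support contains $g$. So we can choose $g\in S$ such that
\begin{equation}\label{typ}
gL_H\subset\Lambda_H(g)\qquad\hbox{for $H=H_0$ and for all coroots $H$.}
\end{equation}
Note that $L_{H_0}=L$. This point has the following property.

\smallskip
$(*)$ \emph{Let $V$ be a nonzero sum of root vectors with $g\exp(\R V)\subset S$. Then one of the nonzero root components of $V$ lies in $\fl$.}

\smallskip
Indeed, as $t\to+\infty$ the lines $\R\Ad(\exp tH_0)V$ converge to $\R E$ for such a component $E$. Hence $\Lambda_{H_0}(g)\exp(\R E)\subset S$, and $(*)$ follows from \eqref{typ} and Lemma \ref{grow}.

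Now let $\alpha$ be tame, with $H$, $\fu^\pm$ and $F_g$ as in Section \ref{sinv}. Put $\fl^+=\fl\cap\fu^+$. Let $\omega=\eta_E$ be an exterior normal of $F_g$. Write $E=E_1+V$ with $E_1\in\fl^+$ and $V\in\fu^+\cap\fl^\perp$. Theorem \ref{invol} and \eqref{typ} give $g\exp(\fl^+)\exp(\R E)\subset S$. Since $\fu^+$ is abelian, $g\exp(\R V)\subset S$. All root components of $V$ are orthogonal to $\fl$, so $V=0$ by $(*)$. We conclude that every exterior normal of $F_g$ lies in $\theta\fl^+$.

We next use an observation that goes back to Bony \cite{Bo}. The distance from $F_g$ is a Lipschitz function on $\fu^-$, and at almost every point its gradient is zero or an exterior normal. It is therefore invariant under translation by
$$\fu^-\cap(\theta\fl^+)^\perp=\{y\in\fu^-:\kappa(y,\fl^+)=0\}.$$
As $0\in F_g$, this subspace is contained in $F_g$. It is $\fa$-stable. If it were nonzero, it would contain a nonzero root vector $y\in\fg^{-\gamma}$ with $\gamma(H)=2$. By $(*)$ we would have $y\in\fl^{-\gamma}$. Since $\kappa(y,\fl^\gamma)=0$, this contradicts Lemma \ref{nondeg}.

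The subspace is therefore zero, which means that $\fl^+=\fu^+\supset\fg^\alpha$. This holds for every tame root, so $L\supset G^\circ$. \qed

\subsection{Proof of Theorem \ref{main}}
Let $u$ be the limit of a subsequence of $(u_j)$, and let $S$ be its extremal set. By Theorem \ref{orbit}, $S$ contains an orbit of $G^\circ$. This orbit is dense and $S$ is closed, so $S=\Gamma\bs G$. Lemma \ref{basic} gives $u=p_\xi$. Since every subsequence of $(u_j)$ has a convergent subsequence, the whole sequence converges to $p_\xi$. \qed

\end{document}
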